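\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Embedded capillary hypersurfaces in a corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a compact connected embedded hypersurface of constant mean curvature in a cone bounded by $n+1$ hyperplanes of $\R^{n+1}$ with independent normals. Suppose that $\Sigma$ meets each hyperplane in a constant angle. It is proved that $\Sigma$ is part of a sphere or of a hyperplane. The angles and the topology are arbitrary, stability is not assumed, and the drop may wet the edges and the vertex. The same holds in any convex cone when the cosine of the contact angle is a linear function of the normal of the wall. The proof rests on a comparison principle which is valid in arbitrary convex containers.
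\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A weightless drop of liquid at rest is round. This is the theorem of Alexandrov \cite{A}: a closed embedded hypersurface of constant mean curvature (CMC) in $\R^{n+1}$ is a sphere. A drop lying on a hyperplane, and meeting it in a constant angle, is round as well (Wente \cite{W1}). Both proofs reflect the drop across moving hyperplanes, and so they depend on the symmetries of the container.

What is the shape of a drop in a corner? Let $K$ be a cone bounded by $k\le n+1$ hyperplanes through the origin with independent outward unit normals $e_1,\dots,e_k$. A CMC hypersurface in $K$ which meets the $i$-th wall in a constant angle $\theta_i$ is called a capillary hypersurface. Choose a vector $a$, of least length, with
\begin{equation}\label{vector}
\ip{a}{e_i}=\cos\theta_i,\qquad i=1,\dots,k.
\end{equation}
The unit sphere centered at $a$ meets the hyperplanes in the prescribed angles, and one asks whether every embedded capillary hypersurface is spherical. For a wedge ($k=2$) the question was raised by McCuan \cite{M}, and again by Choe and Koiso \cite{CK}. For a full corner ($k=n+1$), such as a trihedral angle in $\R^3$, there is not a single direction in which Alexandrov's hyperplanes can be moved.

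The known answers are of three kinds.

i) Some restrict the {\it topology}. An embedded annulus spanning a wedge of $\R^3$ is spherical, by McCuan \cite{M} and Park \cite{P}. Finn and McCuan \cite{FM} treated disks with at most three vertices, with an additional hypothesis when there are three.

ii) Some assume {\it stability}. Choe and Koiso \cite{CK} showed that a stable immersed capillary hypersurface which avoids the edges is spherical if $\theta_i\ge\pi/2$ and its boundary is embedded ($n=2$) or convex ($n\ge3$). Li and Xiong \cite{LX} and Souam \cite{So} obtained related results for angles near $\pi/2$.

iii) Some restrict the {\it angles}. For $\theta=\pi/2$ see Choe and Park \cite{CP}, L\'opez \cite{L}, and Pacella and Tralli \cite{PT}, and for acute angles in a wedge see \cite{M}. Jia, Wang, Xia and Zhang \cite{JWXZ} proved a Heintze--Karcher inequality which settles the case $|a|\le1$, provided that the hypersurface avoids the edges or that $k=2$. But $|a|>1$ whenever a spherical drop spans two or more walls and stays away from the edges.

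In this paper all these restrictions are removed (\S\ref{main}):

\begin{quote}
\em Let $\Sigma$ be a compact connected embedded capillary hypersurface which bounds a drop in a cone formed by at most $n+1$ hyperplanes of $\R^{n+1}$ with independent normals. Suppose that $\Sigma$ is $C^{1,\alpha}$ up to its boundary and transversal to the faces that it meets. Then, for all contact angles in $(0,\pi)$, $\Sigma$ is part of a sphere or of a hyperplane. The same is true in every convex cone if $\cos\theta=\ip ae$ for a fixed vector $a$ of any length, $e$ being the outward normal of the cone.
\end{quote}

The main step (\S\ref{balls}) holds in any convex container. Let $B$ be a ball with the same mean curvature and the same contact angles as the drop. From each point of the drop outside $B$ we let a ball grow toward $B$. If the speeds are chosen correctly, the envelope of these balls has mean curvature at most that of the drop, and its contact angles satisfy an inequality of the favorable sign. Hence the balls cannot cross a nonspherical $\Sigma$.

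The argument owes several ideas to earlier work. It can be viewed as McCuan's spherical reflection \cite{M} followed by a parallel displacement in a hyperbolic metric (Remark \ref{hyp}). Balls which move while keeping their contact angles appear in \cite{CK} and \cite{JWXZ}. We use the maximum principle for a function of two points, in the spirit of Andrews \cite{An} and Brendle \cite{B}. In place of Hopf's lemma we use barriers on sets of small measure (\S\ref{barriers}), an idea which goes back to Berestycki and Nirenberg \cite{BN}. The case of nonpositive mean curvature (\S\ref{negative}) adapts an argument of McCuan and of L\'opez and Pyo \cite{LP}.

Embeddedness cannot be dropped, since Wente \cite{W2} found an immersed nonspherical annulus in a wedge. The classification of {\it immersed} stable hypersurfaces is a different problem, and it is not treated here.

\section{Preliminaries}\label{setting}

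Let $n\ge2$ and let $K\subset\R^{n+1}$ be a closed convex set with nonempty interior $K^\circ$. A {\it normal} of $K$ at $x\in\partial K$ is a unit vector $e$ with $\ip{z-x}{e}\le0$ for all $z\in K$.

By a {\it drop} we mean a compact set $\Omega\subset K$ whose boundary $\Sigma$ relative to $K$ is nonempty, connected, and regular in the following sense. Every $p\in\Sigma$ has a neighborhood in which
\begin{equation}\label{chart}
K=\{\rho_1\le0,\dots,\rho_l\le0\},\qquad \Omega=K\cap\{f\le0\}.
\end{equation}
Here $l\ge0$, the $\rho_i$ are smooth, $f$ is $C^{1,\alpha}$ with $0<\alpha<1$, and these $l+1$ functions vanish at $p$ and have independent gradients. Thus $\Sigma$ is a manifold with corners. For $n=2$ this is the regularity to be expected at an edge when the angles satisfy the strict Concus--Finn condition; see \cite{S}, \cite{Li} and \cite[Lemma 4.3]{FM}. The curvature of $\Sigma$ may be unbounded there.

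Put $\Sigma^\circ=\Sigma\cap K^\circ$ and $\partial\Sigma=\Sigma\cap\partial K$. Denote by $X$ the position vector and by $\nu$ the unit normal of $\Sigma$ pointing out of $\Omega$. Let $A=d\nu$ and $H=\frac1n\tr A$, so that $A=I$ for the unit ball. The tangential part of a vector $v$ is written $v^T$.

Given $a\in\R^{n+1}$, we say that $\Sigma$ is {\it $a$-capillary} if $\Sigma^\circ$ is a smooth hypersurface of constant mean curvature $H$ and
\begin{equation}\label{contact}
\ip{\nu-HX+a}{e}=0
\end{equation}
for every $X\in\partial\Sigma$ and every normal $e$ of $K$ at $X$. These normals are nonnegative combinations of the gradients of those $\rho_i$ which vanish at $X$, so it is enough to check \eqref{contact} on each wall. If $H>0$, then \eqref{contact} says that $\Sigma$ and the sphere $|Hx-a|=1$ meet the supporting hyperplane in the same angle. If $K$ is a cone with vertex $0$, then $\ip Xe=0$. Since the contact angle is given by $\cos\theta=-\ip\nu e$, condition \eqref{contact} then reads $\cos\theta=\ip ae$.

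The hypersurface $\Sigma^\circ$ is connected and real analytic. Hence an analytic function on it either vanishes identically or has a zero set of measure zero. This applies to $|A-HI|^2$, to $|X-c|^2-r$ and to $\ip X\nu$.

The first lemma describes a contact at the boundary. It uses only \eqref{chart}.

\begin{lemma}\label{touch}
Let $p\in\partial\Sigma$, and let $w$ be a $C^1$ function near $p$ whose gradient at $p$ is a positive multiple of a unit vector $b$.

{\rm i)} If $w|_\Omega$ has a local maximum at $p$, then $\ip{b-\nu}{e}\ge0$ for some normal $e$ of $K$ at $p$.

{\rm ii)} If $w|_{\overline{K\setminus\Omega}}$ has a local minimum at $p$, then $\ip{b-\nu}{e}\le0$ for some normal $e$ of $K$ at $p$.
\end{lemma}

\begin{proof}
Let $e_i=\nabla\rho_i/|\nabla\rho_i|$ at $p$. In case i) the Lagrange multiplier rule gives $b=c_0\nu+\sum_{i\ge1} c_ie_i$ with all coefficients nonnegative. Therefore
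$$
\sum_{i\ge1}c_i\ip{b-\nu}{e_i}=\ip{b-\nu}{b-c_0\nu}=(1+c_0)(1-\ip b\nu)\ge0.
$$
If every $\ip{b-\nu}{e_i}$ were negative, then $c_1=\dots=c_l=0$ and $b=\nu$, which is absurd. In case ii) replace $e_i$ by $-e_i$.
\end{proof}

The second is the Minkowski formula for capillary hypersurfaces (\cite{LX}, \cite{JWXZ}).

\begin{lemma}\label{minkowski}
If $K$ is a cone with vertex $0$ and $\Sigma$ is $a$-capillary, then
\begin{equation}\label{mink}
\int_\Sigma(1+\ip a\nu)\,dS=H\int_\Sigma\ip X\nu\,dS,\qquad
\int_\Sigma\ip X\nu\,dS=(n+1)|\Omega|.
\end{equation}
\end{lemma}

\begin{proof}
The vector field $Z=(1+\ip a\nu)X-\ip X\nu(\nu+a)$ is tangent to $\Sigma$ and continuous on $\Sigma$. Its divergence on $\Sigma^\circ$ is $n(1+\ip a\nu-H\ip X\nu)$, which is bounded. By \eqref{contact}, $\ip Ze=0$ on $\partial\Sigma$, so $Z$ has no flux through the boundary. This gives the first formula. The second is the divergence theorem in $\Omega$.
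\end{proof}

\section{Barriers}\label{barriers}

Let $\Sigma$ be $a$-capillary. We shall move $\Sigma$ slightly, so that \eqref{contact} becomes a strict inequality, and so that the mean curvature changes strictly near $\partial\Sigma$ and near a given set of measure zero.

\begin{lemma}\label{barrier}
Let $E\subset\Sigma^\circ$ be relatively closed and of measure zero. There is a continuous function $u$ on $K$ with $\Omega=\{u\le0\}$ and $\Sigma=\{u=0\}$ which has the following properties. For small $\varepsilon\ne0$ the set $\Omega_\varepsilon=\{u\le\varepsilon\}$ is compact, and its relative boundary $\Sigma_\varepsilon=\{u=\varepsilon\}$ is regular as in \eqref{chart} {\rm(}with exponent $\alpha/2${\rm)}, is smooth in $K^\circ$, and tends to $\Sigma$ as $\varepsilon\to0$. Denote its normal and curvatures by $\nu_\varepsilon,A_\varepsilon,H_\varepsilon$. Then:

{\rm (a)} At each $X\in\partial\Sigma_\varepsilon$ and for each normal $e$ of $K$ at $X$,
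$$\varepsilon\ip{\nu_\varepsilon-HX+a}{e}<0.$$

{\rm (b)} Let $\varepsilon_j\to0$, $\varepsilon_j\ne0$, and let $q_j\in\Sigma^\circ_{\varepsilon_j}$ satisfy $\varepsilon_j(H_{\varepsilon_j}(q_j)-H)\le0$. Then a subsequence of $q_j$ converges to a point $q\in\Sigma^\circ\setminus E$, and along it $\nu_{\varepsilon_j}(q_j)\to\nu(q)$ and $A_{\varepsilon_j}(q_j)\to A(q)$.
\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many small charts \eqref{chart}, and let $\chi_m$ be a subordinate partition of unity near $\Sigma$. In each chart choose a smooth vector field $\xi_m$ with $\ip{\xi_m}{\nabla\rho_i}=0$ for all $i$ and $\ip{\xi_m}{\nabla f}>0$. The flow $\Phi_s$ of $\sum\chi_m\xi_m$ preserves $K$. For small $\delta$ the hypersurfaces $\Sigma^s=\Phi_s(\Sigma)$, $|s|<\delta$, foliate a neighborhood of $\Sigma$ in $K$. Put $F=s$ on $\Sigma^s$, and extend $F$ continuously to $K$ by the values $\pm\delta$. Near $\Sigma$ the function $F$ solves $f(\Phi_{-F(x)}(x))=0$. So it is locally the restriction of a $C^{1,\alpha}$ function with nonzero gradient, and it is smooth in $K^\circ$.

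Let $d=\min\{1,\operatorname{dist}(\cdot,\partial K)\}$. Write $\Sigma$ locally as a $C^{1,\alpha}$ graph, subtract a linear function, and apply the interior Schauder estimate \cite{GT} on balls of radius comparable to $d$. This gives $|A|\le Cd^{\alpha-1}$. Now $\Phi_s$ differs from the identity by $O(s)$ in $C^2$ and changes $d$ by a bounded factor. Hence near $\Sigma$
\begin{equation}\label{collar}
|D^2F|\le Cd^{\alpha-1},\quad |H^s-H|\le C|s|d^{\alpha-1},\quad |\ip{\nu^s-HX+a}{e}|\le C|s|.
\end{equation}
Here $\nu^s,H^s$ belong to $\Sigma^s$, and the last inequality holds on each wall of $\partial\Sigma^s$, with $e=\nabla\rho_i/|\nabla\rho_i|$.

We shall take $u=F/g$, where $g$ is of class $C^{1,\alpha/2}$, smooth in $K^\circ$, and bounded between positive constants. Then $\Sigma_\varepsilon=\{F-\varepsilon g=0\}$ is regular for small $\varepsilon$. At one of its points $s=\varepsilon g$ and
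$$\nu_\varepsilon=\nu^s-\varepsilon\,(\nabla g)^T/|\nabla F|+O(\varepsilon^2).$$
So \eqref{collar} yields, on the boundary,
\begin{equation}\label{angle}
\ip{\nu_\varepsilon-HX+a}{e}=-\varepsilon\Big(\frac{\ip{\nabla g}{e^T}}{|\nabla F|}+R_1\Big)+O(\varepsilon^2),\qquad |R_1|\le Cg,
\end{equation}
where $C$ does not depend on $g$. Let $\tr_\varepsilon$ denote the trace over the tangent space of $\Sigma_\varepsilon$. From $nH_\varepsilon=\tr_\varepsilon D^2(F-\varepsilon g)/|\nabla F-\varepsilon\nabla g|$ and \eqref{collar} we get, in the interior,
\begin{equation}\label{mean}
n(H_\varepsilon-H)=-\varepsilon\,\frac{\tr_\varepsilon D^2g+R_2}{|\nabla F-\varepsilon\nabla g|},\qquad |R_2|\le C'd^{\alpha-1},
\end{equation}
where $C'$ depends on $g$ only through a bound for $\|g\|_{C^1}$. We construct $g=g_0-\eta g_1+g_2$ in three steps.

{\it Step 1.} There is a smooth compactly supported $\psi\ge0$ with $\ip{\nabla\psi}{e^T}>0$ on each wall of $\partial\Sigma$. Indeed, at $p\in\partial\Sigma$ the vectors $(\nabla\rho_i)^T$ are independent. The point $\sum c_i(\nabla\rho_i)^T$ of their convex hull nearest to $0$ has positive inner product with each of them. Hence $k=\sum c_i\rho_i-|x-p|^2$ satisfies $\ip{\nabla k}{(\nabla\rho_i)^T}>0$ on $\Sigma$ near $p$. Also $k\le-|x-p|^2$ on $K$ near $p$. Compose $k$ with a smooth nondecreasing function which vanishes below a small negative number and has positive derivative at $0$, and cut off away from $p$. The result satisfies the required inequality strictly near $p$ and weakly on all of $\partial\Sigma$. A finite sum of such functions gives $\psi$.

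Put $g_0=\exp(\Lambda\psi)$. If $\Lambda$ is large, then the bracket in \eqref{angle} has a positive lower bound for all $g$ which are $C^1$-close to $g_0$ and all small $\varepsilon$. This gives (a). From now on $g$ stays in this $C^1$-neighborhood, so that $C'$ is fixed.

{\it Step 2.} Let $\beta=\alpha/2$ and $g_1=\sum_m\chi_m\sum_i|\rho_{m,i}|^{1+\beta}$, where the $\rho_{m,i}$ belong to the $m$-th chart. The tangential parts of the $\nabla\rho_{m,i}$ are bounded away from zero. Therefore
$$\tr_\varepsilon D^2g_1\ge c\,d^{\beta-1}-C\quad\text{on }\Sigma_\varepsilon^\circ,$$
with $c>0$. Fix a small $\eta>0$. Since $\beta<\alpha$, there is $d_0>0$ such that for all small $\varepsilon$
\begin{equation}\label{near}
\tr_\varepsilon D^2(g_0-\eta g_1)+C'd^{\alpha-1}<-2\quad\text{where } d\le d_0.
\end{equation}
Where $d\ge d_0/2$ the left side of \eqref{near} is at most $M-1$, for some constant $M>0$.

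{\it Step 3.} The set $E_0=E\cap\{d\ge d_0\}$ is compact. Choose a smooth open set $D\Subset\Sigma^\circ$, $D\ne\Sigma$, containing $E_0$, and a function $0\le\zeta\in C_c^\infty(D)$ equal to $1$ near $E_0$. Let $\chi\in C^\infty_c(D)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $E_0$, and solve
$$\Delta_\Sigma w=-M\chi\ \text{ in } D,\qquad w=0\ \text{ on }\partial D.$$
As $E_0$ has measure zero, $\|\chi\|_{L^{n+1}}$ can be taken arbitrarily small. By the $W^{2,n+1}$ estimate \cite{GT}, so can $\|w\|_{C^1}$. Thus $g_2=\zeta w$ is as small as we wish in $C^1$, while
$$\Delta_\Sigma g_2\le1\ \text{ on }\Sigma^\circ,\qquad \Delta_\Sigma g_2=-M\ \text{ on }E_0.$$
Extend $g_2$ to be constant along short normal segments, and multiply it by a fixed cutoff in the normal direction so that it has compact support in $K^\circ$. Then $\tr_\varepsilon D^2g_2$ tends uniformly to $\Delta_\Sigma g_2$ as $\varepsilon\to0$.

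For small $\varepsilon$ the numerator in \eqref{mean} is now negative where $d\le d_0$, and also in a fixed neighborhood of $E_0$. There $\varepsilon(H_\varepsilon-H)>0$. Hence a limit point $q$ of the sequence in (b) has $d(q)\ge d_0$ and $q\notin E$. Near $q$ the function $u$ is smooth with nonzero gradient, and (b) follows.
\end{proof}

\section{Moving balls}\label{balls}

In this section $K$ need not be a cone.

\begin{prop}\label{compare}
Let $\Sigma$ be $a$-capillary with $H=1$, and suppose that $\Sigma$ is not part of a sphere. Let $B$ be the open unit ball centered at $a$. Let $G$ be a relatively open and closed subset of $\Omega\setminus\overline B$ such that
\begin{equation}\label{wet}
\ip{x-a}{e}\le1\quad\text{for every normal $e$ of $K$ at every }x\in G\cap\partial K.
\end{equation}
Then
\begin{equation}\label{hull}
K\cap\operatorname{conv}(\{x\}\cup\overline B)\subset\Omega\qquad\text{for every }x\in G.
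\end{equation}
\end{prop}

\begin{proof}
After a translation we may assume $a=0$, so that $\ip{\nu-X}{e}=0$ on $\partial\Sigma$. For two points $x,q$ and for $t>0$ write
$$s=|x|^2-1,\qquad \sigma=|q|^2-1,\qquad \tau=t/s.$$
The set $G_t=\{x\in G:s\ge t\}$ is compact. To $x\in G_t$ we attach the closed ball $\tau x+(1-\tau)\overline B$. As $t$ decreases from $s$ to $0$, this ball grows from the point $x$ to $\overline B$. Define
$$C_t=K\cap\bigcup_{x\in G_t}\big(\tau x+(1-\tau)\overline B\big).$$
The set $C_t$ is compact, and it is empty for large $t$. If $t_j\to t>0$, then every limit of points of $C_{t_j}$ lies in $C_t$. Since $\Omega$ is closed, \eqref{hull} will follow once we show that $C_t\subset\Omega$ for all $t>0$.

The balls are described by the function
\begin{equation}\label{P}
P(x,q)=s\sigma+2t(1-\ip xq)+t^2.
\end{equation}
In fact, expanding the squares gives
\begin{equation}\label{P2}
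P=s\big(|q-\tau x|^2-(1-\tau)^2\big)=(s-t)(\sigma-t)+t|x-q|^2.
\end{equation}
So $q$ lies in the ball attached to $x$ if and only if $P(x,q)\le0$.

{\it Step 1: a point of contact.} Let $t_0$ be the infimum of those $t>0$ for which $C_{t'}\subset\Omega$ whenever $t'\ge t$. Suppose that $t_0>0$.

We first note that $C_{t_0}\subset\Omega$. Let $q=\tau x+(1-\tau)b\in C_{t_0}$, with $b\in\overline B$ and $\tau<1$. The points $\tau'x+(1-\tau')b$, $\tau<\tau'\le1$, lie on the segment from $q$ to $x$, hence in $K$. So they lie in $C_{\tau's}\subset\Omega$, and they tend to $q$. Consequently there are numbers $t_j\uparrow t_0$ with $C_{t_j}\not\subset\Omega$.

Since $\Sigma$ is not spherical, the set
$$E=\{p\in\Sigma^\circ:\ A(p)=I\ \text{ or }\ |p|^2=1+t_0\}$$
has measure zero. Let $u$ be the function which Lemma \ref{barrier} provides for $E$, and put $\varepsilon_j=\max_{C_{t_j}}u$. Then $\varepsilon_j>0$ and $\varepsilon_j\to0$. Let the maximum be attained at $q_j$, and let $x_j\in G_{t_j}$ be a point whose ball contains $q_j$.

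Fix a large $j$ and drop the index. As $q\notin\Omega$, we have $q\ne x$ and $s>t$. In particular $G_t$ is a neighborhood of $x$ in $\Omega$. By the choice of $\varepsilon$, $P>0$ on $G_t\times\{u>\varepsilon\}$. Therefore
\begin{equation}\label{min}
P\ge0\ \text{ on }\ G_t\times\{u\ge\varepsilon\},\qquad P(x,q)=0.
\end{equation}
Put $w=q-x$. By \eqref{P2},
\begin{equation}\label{product}
(s-t)(t-\sigma)=t|w|^2,
\end{equation}
and so $t>\sigma$. Differentiating \eqref{P} we find
\begin{align*}
\nabla_qP&=2(s-t)\,b, & b&=q+\frac{t}{s-t}\,w,\\
\nabla_xP&=-2(t-\sigma)\,b', & b'&=x+\frac{t}{t-\sigma}\,w.
\end{align*}
Here $b=(q-\tau x)/(1-\tau)$ is a unit vector by \eqref{P2}. The difference $b-b'$ is parallel to $w$, and by \eqref{product}
$$\ip{b+b'}{w}=(\sigma-s)+(t-\sigma)+(s-t)=0.$$
Hence $b'=\mathcal Rb$, where $\mathcal R$ is the reflection in the hyperplane $w^\perp$. In particular $b'$ is a unit vector too.

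{\it Step 2: the contact is interior.} Suppose that $q\in\partial K$, and let $e$ be any normal of $K$ at $q$. By convexity $\ip we\ge0$, so $\ip{b-q}{e}\ge0$. By Lemma \ref{barrier}(a), $\ip{\nu_\varepsilon-q}{e}<0$. Thus $\ip{b-\nu_\varepsilon}{e}>0$ for every $e$. This contradicts Lemma \ref{touch} ii), applied to $\Omega_\varepsilon$ and $P(x,\cdot)$. So $q\in\Sigma_\varepsilon^\circ$, and \eqref{min} gives $\nu_\varepsilon(q)=b$.

Next, $-P(\cdot,q)$ has a local maximum on $\Omega$ at $x$, and its gradient there is a positive multiple of $b'$. Suppose that $x\in\partial K$. Since $q\in K^\circ$, every normal $e$ of $K$ at $x$ has $\ip we<0$, that is,
\begin{equation}\label{strict}
\ip{b'-x}{e}<0.
\end{equation}
If $x\in\partial\Sigma$, this says that $\ip{b'-\nu}{e}<0$ for every $e$, which contradicts Lemma \ref{touch} i). If $x\notin\Sigma$, then $\Omega$ coincides with $K$ near $x$, so $b'$ is itself a normal of $K$ at $x$. Taking $e=b'$ in \eqref{strict} we get $\ip{x}{b'}>1$, which contradicts \eqref{wet}. Hence $x\in K^\circ$. As the gradient does not vanish, $x\in\Sigma^\circ$ and $\nu(x)=b'$.

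{\it Step 3: the second derivative.} Move $x$ and $q$ along geodesics of $\Sigma$ and $\Sigma_\varepsilon$ with velocities $v$ and $v'$. The accelerations are $-A(v,v)b'$ and $-A_\varepsilon(v',v')b$. So one half of the second derivative of $P$ equals
\begin{multline*}
\sigma|v|^2+(t-\sigma)A(v,v)+s|v'|^2-(s-t)A_\varepsilon(v',v')\\
+4\ip xv\ip q{v'}-2t\ip v{v'}.
\end{multline*}
From $v\perp b'$, $v'\perp b$ and \eqref{product} we obtain
$$\ip xv\ip q{v'}=\frac{t^2\ip wv\ip w{v'}}{(t-\sigma)(s-t)}=t\,\frac{\ip wv\ip w{v'}}{|w|^2}.$$
Thus the two mixed terms add up to $-2t\ip{\mathcal Rv}{v'}$. The reflection $\mathcal R$ maps $T_x\Sigma$ onto $T_q\Sigma_\varepsilon$, so we may write $v'=\mathcal Rz$ with $z\in T_x\Sigma$. Then \eqref{min} yields
\begin{equation}\label{hessian}
t|v-z|^2+S(v,v)-T(z,z)\ge0\qquad\text{for all }v,z\in T_x\Sigma,
\end{equation}
where
$$S=(t-\sigma)\big(A(x)-I\big),\qquad T=(s-t)\,\mathcal R\big(A_\varepsilon(q)-I\big)\mathcal R.$$
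Taking $v=z$ we see that $S\ge T$. Since $\tr S=0$, it follows that $H_\varepsilon(q)\le1$.

{\it Step 4: the limit.} Restore the index $j$. By Step 3 and Lemma \ref{barrier}(b) we may assume that $q_j\to q_\infty\in\Sigma^\circ\setminus E$, that $A_{\varepsilon_j}(q_j)\to A(q_\infty)$, and that $s_j\to s_\infty$. Express $S_j$ and $T_j$ in orthonormal bases. Along a subsequence $T_j$ converges to a matrix $T$ of $(s_\infty-t_0)(A(q_\infty)-I)$, and $\tr T=0$. The matrices $S_j-T_j$ are nonnegative and their traces tend to $0$. Hence $S_j\to T$ as well, and \eqref{hessian} becomes
$$t_0|v-z|^2+T(v,v)-T(z,z)\ge0.$$
The left side vanishes at $v=z$, so its derivative in $v$ vanishes there. This means that $T=0$.

Therefore $A(q_\infty)=I$ or $s_\infty=t_0$. In the second case \eqref{product} shows that $|q_j-x_j|\to0$, and so $|q_\infty|^2=1+t_0$. In both cases $q_\infty\in E$, a contradiction. Hence $t_0=0$.
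\end{proof}

\begin{remark}\label{hyp}
Regard the ball $|x|^2<1+t$ as the Poincar\'e model of hyperbolic space. By \eqref{P2}, the ball attached to $x$ is hyperbolically congruent to $\overline B$, and its hyperbolic center is the image of $x$ under inversion in the sphere $|x|^2=1+t$. Inversion alone changes the mean curvature by an amount whose sign is hard to control when $H>0$ (see \cite{M}). The parallel displacement removes this difficulty.
\end{remark}

\section{Theorem}\label{main}

\begin{theorem}\label{thm}
Let $K\subset\R^{n+1}$, $n\ge2$, be a closed convex cone with vertex $0$ and nonempty interior. Let $\Omega\subset K$ be a drop whose free boundary $\Sigma$ has constant mean curvature $H$. Suppose that for some $a\in\R^{n+1}$ the contact angle satisfies
$$\cos\theta=\ip ae$$
along $\partial\Sigma$ on each wall, $e$ being the outward unit normal of the wall. Then $\Sigma$ is part of a sphere or of a hyperplane.

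In particular this holds

{\rm 1)} if $K$ is bounded by $k\le n+1$ hyperplanes with independent normals, for arbitrary constant angles $\theta_1,\dots,\theta_k$;

{\rm 2)} if $K$ is a convex circular cone or a regular pyramid, for an arbitrary constant angle $\theta$.
\end{theorem}

In case 1) the vector $a$ is given by \eqref{vector}, and in case 2) it lies on the axis. Before the proof we examine condition \eqref{wet}. In a cone it can fail only at the vertex, and then $K\setminus\{0\}$ is foliated by capillary spheres.

\begin{lemma}\label{cone}
Under the hypotheses of Theorem \ref{thm} the following hold.

{\rm i)} $|\ip ae|<1$ for every normal $e$ of $K$ at a point of $\Sigma\cup(\Omega\setminus\{0\})$.

{\rm ii)} Suppose that $|a|>1$, that $0\in\Omega$, and that $K$ has a normal $e_0$ at $0$ with $\mp\ip a{e_0}\ge1$. Then $0\notin\Sigma$ and
\begin{equation}\label{narrow}
\pm\ip ax>\sqrt{|a|^2-1}\;|x|\qquad\text{for all }x\in K\setminus\{0\}.
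\end{equation}
\end{lemma}

\begin{proof}
At a point of $\partial\Sigma$ we have $|\ip ae|=|\ip\nu e|<1$ by transversality. If $x\in\Omega\cap\partial K$ and $x\ne0$, then the ray through $x$ leaves $\Omega$ at a point of $\partial\Sigma$, where $K$ has the same normals as at $x$. This proves i).

In ii) it follows that $0\notin\Sigma$. So $\Omega$ is a neighborhood of $0$ in $K$, and i) applies to the normals at every nonzero point of $\partial K$. Consider the connected cap $\{e:|e|=1,\ \mp\ip ae\ge1\}$. If a vector $e$ of this cap is a normal at $0$, then it is a normal nowhere else, and so $\ip xe<0$ on $K\setminus\{0\}$. The set of such $e$ is therefore open in the cap. It is also closed and contains $e_0$. Hence $\ip xe<0$ for all $e$ in the cap and all $x\in K\setminus\{0\}$. Since the cap has angular radius $\arccos(1/|a|)$, this is \eqref{narrow}.
\end{proof}

Assume \eqref{narrow}, with $|a|>1$. For $x\in K\setminus\{0\}$ the equation $|hx-a|=1$ has two distinct real roots $h_-(x)<h(x)$, both with the sign of $\ip ax$. Put
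$$\ell=1/|h|,\qquad \ell(0)=0.$$
The function $\ell$ is homogeneous of degree one, and it is smooth and positive on $K\setminus\{0\}$. Let $b=h(x)x-a$. Then $|b|=1$, $\ip bx>0$ and $\nabla\ell=\ell\,b/\ip bx$. So the level sets of $\ell$ are pieces of spheres, with normal $b$ and second fundamental form $hI$. Such spheres are used for comparison in \cite{FM}.

\begin{lemma}\label{spheres}
In the situation of Lemma \ref{cone} {\rm ii)}, let $u$ be as in Lemma \ref{barrier} and let $|\varepsilon|$ be small.

{\rm i)} If $\varepsilon<0$, then $\ell$ attains its maximum over $\Omega_\varepsilon$ at a point $q\in\Sigma_\varepsilon^\circ$, and $A_\varepsilon(q)\ge h(q)I$.

{\rm ii)} If $\varepsilon>0$, then $\ell$ attains its minimum over $\{u\ge\varepsilon\}$ at a point $q\in\Sigma_\varepsilon^\circ$, and $A_\varepsilon(q)\le h(q)I$.
\end{lemma}

\begin{proof}
The function $\ell$ is proper and increases along rays, so the extremum is attained at some $q\in\Sigma_\varepsilon$. If $q\in\partial K$, then $\ip{b-\nu_\varepsilon}{e}=-\ip{\nu_\varepsilon+a}{e}$ has the sign of $\varepsilon$ for every normal $e$, by Lemma \ref{barrier}(a). This contradicts Lemma \ref{touch}. So $\Sigma_\varepsilon$ touches a level set of $\ell$ at an interior point, from inside in case i) and from outside in case ii).
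\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
The case $H\le0$ is treated in \S\ref{negative}. Let $H>0$, and rescale so that $H=1$. Suppose that $\Sigma$ is not part of a sphere. Let $B$ be the open unit ball centered at $a$, and put
$$\varphi=1-\ip{X-a}{\nu}.$$
We claim that $\varphi$ does not change sign on $\Sigma$.

Observe first what Proposition \ref{compare} gives when $G$ is nonempty. By \eqref{hull} the relatively open set $B\cap K$ lies in $\Omega$, so it does not meet $\Sigma$. Moreover, if $x\in G\cap\Sigma^\circ$, then the segment from $x$ to $a+\nu(x)$ starts in $\Omega$, and so $\ip{a+\nu-x}{\nu}\le0$. Thus
\begin{equation}\label{sign}
\Sigma\cap B=\emptyset,\qquad \varphi\le0\ \text{ on }G\cap\Sigma^\circ.
\end{equation}
Note also that $\Sigma^\circ\setminus\partial B$ is dense in $\Sigma$, by analyticity.

{\it Case 1: \eqref{wet} holds for $G=\Omega\setminus\overline B$.} If $G$ is empty, then $|X-a|\le1$ on $\Sigma$, and $\varphi\ge0$. Otherwise \eqref{sign} shows that $\Sigma^\circ\setminus\partial B\subset G$ and that $\varphi\le0$ on $\Sigma$.

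{\it Case 2: \eqref{wet} fails for $G=\Omega\setminus\overline B$.} In a cone $\ip{x-a}{e}=-\ip ae$. So by Lemma \ref{cone} i) the failure occurs at the vertex: $0\in\Omega$, and $-\ip a{e_0}>1$ for a normal $e_0$ at $0$. Hence \eqref{narrow} holds with the plus sign, and $h=1/\ell$. This time take
$$G=\{x\in\Omega:\ell(x)>1\}.$$
A point $x\in K\setminus\{0\}$ lies in $B$ if and only if $h_-(x)<1<h(x)$, and $\{\ell=1\}\subset\partial B$. Therefore $G$ is open and closed in $\Omega\setminus\overline B$. It does not contain $0$, so it satisfies \eqref{wet}.

Suppose that $G$ is empty, so that $h\ge1$ on $\Omega\setminus\{0\}$. Apply Lemma \ref{barrier} with $E$ the set of umbilical points. For $\varepsilon<0$, Lemma \ref{spheres} i) gives a point of $\Sigma_\varepsilon^\circ$ at which $A_\varepsilon\ge I$. Let $\varepsilon\uparrow0$. By Lemma \ref{barrier}(b) there is a point of $\Sigma^\circ\setminus E$ at which $A\ge I$. Since $H=1$, this point is umbilical, a contradiction.

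So $G$ is nonempty and \eqref{sign} holds. Then $\Sigma$ is covered by the disjoint relatively closed sets $\{h\le1\}$ and $\{h_-\ge1\}$. It meets the first one, because the maximum of $\ell$ over $\Omega$ is attained on $\Sigma$. Being connected, it lies in the first one. Hence again $\Sigma^\circ\setminus\partial B\subset G$, and $\varphi\le0$ on $\Sigma$. The claim is proved.

By \eqref{mink}, $\int_\Sigma\varphi\,dS=0$. Therefore $\ip{X-a}{\nu}\equiv1$. The identity
$$\Delta_\Sigma\ip{X-a}{\nu}=nH-|A|^2\ip{X-a}{\nu}$$
now gives $|A|^2=n$, that is, $A=I$. Hence $\Sigma$ is part of a sphere, contrary to our assumption.
\end{proof}

The theorem also decides when a drop can span all the walls without reaching an edge. For annuli in a wedge of $\R^3$ the following criterion is due to McCuan \cite{M}.

\begin{cor}
Let $K$ be bounded by $k$ hyperplanes with independent normals, $2\le k\le n+1$, and let $\alpha_{ij}$ be the dihedral angles. A drop whose free boundary is capillary with angles $\theta_i$, meets every wall and avoids the edges exists if and only if
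\begin{equation}\label{exist}
\theta_i+\theta_j>\pi+\alpha_{ij}\qquad\text{for all }i\ne j.
\end{equation}
Every such drop is the intersection of $K$ with a ball.
\end{cor}

\begin{proof}
By Theorem \ref{thm}, $\Sigma$ is umbilical. Its boundary on each wall is a closed $(n-1)$-manifold. So $\Sigma$ lies on a sphere $\partial B$, and its boundary on the $i$-th wall is the whole rim of the closed cap which that wall cuts from $\partial B$. Each rim is disjoint from the other caps. It follows that the caps are pairwise disjoint and that $\Sigma=\partial B\cap K$. If $\Omega$ lay on the outer side of $\Sigma$, then $\Omega\cup(\overline B\cap K)$ would be compact and open in $K$, which is impossible. Hence $\Omega=\overline B\cap K$.

The $i$-th cap has angular radius $\pi-\theta_i$, and the centers of the $i$-th and $j$-th caps are at angular distance $\pi-\alpha_{ij}$. So the caps are disjoint exactly when \eqref{exist} holds. Conversely, if \eqref{exist} holds, then the unit ball centered at $a$ gives a drop of the required kind.
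\end{proof}

\begin{remark}
The hypothesis $\cos\theta=\ip ae$ is necessary for the conclusion of Theorem \ref{thm}. Indeed, $HX-\nu$ is a constant vector on a connected umbilical hypersurface, and this vector can be taken as $a$.
\end{remark}

\begin{remark}
Proposition \ref{compare} also gives information in a convex polyhedron $K$ with any number of walls. Suppose that a ball $B$ meets the hyperplanes of all the walls in the prescribed angles. Let $\Omega$ be a nonspherical capillary drop which avoids the edges and has the same mean curvature as $B$. Then \eqref{wet} holds on $\Omega$, and so either $\Omega\subset\overline B$ or $\overline B\cap K\subset\Omega$.
\end{remark}

\section{Nonpositive mean curvature}\label{negative}

It remains to prove Theorem \ref{thm} when $H\le0$. Here the spherical reflection of \cite{M} and \cite{LP} suffices. We give the details because of the corners.

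\begin{lemma}\label{star}
If $H\le0$, then $\Omega$ is star-shaped with respect to $0$. In particular $0\in\Omega$.
\end{lemma}

\begin{proof}
For $t>0$ consider the compact subset
$$C_t=\{\lambda x:\ x\in\Omega,\ 0<\lambda\le1,\ \lambda|x|^2\ge t\}$$
of $K$. We must show that $C_t\subset\Omega$ for all $t$. If not, then $t_0=\inf\{t:C_t\subset\Omega\}$ is positive. By increasing $\lambda$ one sees that $C_{t_0}\subset\Omega$. The set $E=\{\ip X\nu=0\}\cap\Sigma^\circ$ has measure zero, by \eqref{mink} and analyticity. Let $u$ be given by Lemma \ref{barrier} for this $E$. For $t<t_0$ the number $\varepsilon=\max_{C_t}u$ is positive, and it tends to $0$ as $t\uparrow t_0$.

Let the maximum be attained at $q=\lambda x$. Then $\lambda<1$. Put $r=\lambda|x|^2$. The inversion $J(z)=rz/|z|^2$ preserves $K\setminus\{0\}$, sends $x$ to $q$, and maps a neighborhood of $x$ in $\Omega$ into $C_t\subset\Omega_\varepsilon$. Since $q\in\Sigma_\varepsilon$, it follows that $x\in\Sigma$. Moreover $u\circ J$ has a local maximum on $\Omega$ at $x$. Its gradient there is a positive multiple of $b=\mathcal R\nu_\varepsilon(q)$, where $\mathcal R$ is the reflection in $x^\perp$.

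If $x\in\partial K$, then every normal $e$ at $x$ is a normal at $q$, and $\mathcal Re=e$. So $\ip{b-\nu(x)}{e}=\ip{\nu_\varepsilon(q)+a}{e}<0$, which contradicts Lemma \ref{touch} i). Thus $x$ and $q$ are interior points, $\nu(x)=\mathcal R\nu_\varepsilon(q)$, and $J(\Sigma)$ touches $\Sigma_\varepsilon$ from inside. The segment from $q$ to $x$ lies in $C_t$. Hence $\ip q{\nu_\varepsilon(q)}\le0$, which means that $\ip x{\nu(x)}\ge0$. By the formula for the mean curvature of an inverted hypersurface,
\begin{equation}\label{invert}
H_\varepsilon(q)\le\frac H\lambda-\frac2r\ip x{\nu(x)}\le H-\frac2r\ip x{\nu(x)}\le H.
\end{equation}

Let $t\uparrow t_0$. By Lemma \ref{barrier}(b), along a sequence $q$ tends to a point $q_\infty\in\Sigma^\circ\setminus E$ and $H_\varepsilon(q)\to H$. Since $r$ is bounded, \eqref{invert} gives
$$\ip q{\nu_\varepsilon(q)}=-\lambda\ip x{\nu(x)}\to0.$$
So $q_\infty\in E$, a contradiction.
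\end{proof}

\begin{proof}[Proof of Theorem \ref{thm} for $H\le0$]
By \eqref{mink},
\begin{equation}\label{nonpos}
\int_\Sigma(1+\ip a\nu)\,dS\le0.
\end{equation}
If $|a|\le1$, this forces $\nu\equiv-a$, and $\Sigma$ is part of a hyperplane.

Let $|a|>1$. For $c\in K$ the divergence theorem gives
$$\int_\Sigma\ip c\nu\,dS=-\int_{\Omega\cap\partial K}\ip ce\,dS\ge0.$$
So $\int_\Sigma(1+\ip{a-c}{\nu})\,dS\le0$ by \eqref{nonpos}, and therefore $|a-c|\ge1$. Thus the open unit ball centered at $a$ is disjoint from $K$. A separating hyperplane gives a normal $e_0$ of $K$ at $0$ with $\ip a{e_0}\ge1$. By Lemmas \ref{star} and \ref{cone}, \eqref{narrow} holds with the minus sign, and $h=-1/\ell$.

Let $\ell_{\min}$ and $\ell_{\max}$ be the extreme values of $\ell$ on $\Sigma$, and apply Lemma \ref{barrier} with $E=\emptyset$. For $\varepsilon<0$ the point $q$ of Lemma \ref{spheres} i) satisfies $H_\varepsilon(q)\ge-1/\ell(q)$, and $\ell(q)\to\ell_{\max}$ as $\varepsilon\uparrow0$. By Lemma \ref{barrier}(b), along a sequence either $H_\varepsilon(q)<H$ or $H_\varepsilon(q)\to H$. In both cases
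$$-1/\ell_{\max}\le H.$$
In the same way Lemma \ref{spheres} ii) gives, as $\varepsilon\downarrow0$,
$$H\le-1/\ell_{\min}.$$
Hence $\ell_{\max}\le\ell_{\min}$. So $\Sigma$ lies in a level set of $\ell$, which is part of a sphere.
\end{proof}

\end{document}
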